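\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\bL}{\mathbf L}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}}
\newcommand{\prf}{\medskip\noindent{\em Proof.} }
\newcommand{\QED}{{\em Q.E.D.}\medskip}

\begin{document}

\begin{center}
{\Large\bf Unitary highest weight modules of $\W$-algebras\\[2mm]
from unitary representations of complex Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
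\end{center}

\vspace{1cm}

\begin{abstract}
We consider the principal $\W$-algebra of a simply laced Lie algebra $\g$ of
rank $r$ at central charge $r<c<r+4h^\vee\dim\g$. Every irreducible highest
weight module, untwisted or twisted, is realized as the space of invariants in
the tensor product of a level one module with an irreducible Harish-Chandra
module of a complex reductive group. We prove that it is unitary if and only if
the Harish-Chandra module is unitary. The group is defined by an automorphism
with which the constituents of the coset construction are twisted. A formula
for the signature characters and some examples are also given.
\end{abstract}

\newpage

\section{Introduction}

The unitary highest weight modules of the Virasoro algebra have been known
since \cite{FQS,GKO}, but the corresponding problem for the principal
$\W$-algebras of higher rank has remained largely open. For a simply laced Lie
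algebra $\g$ of rank $r$, the coset construction produces a unitary discrete
series with $c<r$ \cite{ACL}. For $c>r$, necessary conditions were extracted
from the Gram matrices of the $\W_N$-algebras in \cite{ACHMP}. Carpi, Tanimoto
and Weiner \cite{CTW} classified the unitary highest weight modules of $\W_3$
for $2\le c\le 98$. Kac, M\"oseneder Frajria and Papi \cite{KMP} have recently
proved that principal $\W$-algebras are unitary for infinitely many levels.
We know of no classification at $c>r$ in types $D$ and $E$, or in the twisted
sectors.

Our purpose is to treat all simply laced $\g$, and the sectors of all diagram
automorphisms, in the range
\begin{equation}
r<c<r+4h^\vee\dim\g .
\label{range}
\end{equation}
This reads $2<c<98$ for $sl_3$ and $8<c<29768$ for $E_8$. We attach to each
highest weight an irreducible Harish-Chandra module $Y$ of a {\em complex}
reductive group, and show that the irreducible $\W$-module is unitary exactly
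when $Y$ is. Every irreducible Harish-Chandra module with real infinitesimal
character of the simply connected complex group of $\g$ occurs as such a $Y$.
The unitarity problem for $\W$-algebras in the range (\ref{range}) is thereby
identified with that for complex groups, to which the classifications of
\cite{Vogan,Barbasch} and the algorithm of \cite{ALTV} apply.

The method comes from the twisted Wakimoto construction of Feh\'er and Pusztai
\cite{FP}, which builds on the work of Szczesny \cite{Sz}. If a realization of
a vertex algebra is equivariant under an automorphism, then twisted modules are
obtained by twisting the constituent fields. In \cite{FP} this is done for
arbitrary finite order automorphisms, inner ones included, with explicit
correction terms. We apply the same principle to the coset realization of the
$\W$-algebra, taken at a non-real level, and to its BRST ghosts. Inner
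automorphisms act trivially on the $\W$-algebra, so we may choose the inner
part of the twist freely. We choose it to absorb the imaginary part of the
highest weight. All reducibility is then governed by the zero modes of the
twisted currents, and these span the Lie algebra of our group.

Several other ingredients have precedents. The passage from $Y$ to a
$\W$-module resembles the Arakawa--Suzuki functor \cite{AS} and its unitarity
preserving version \cite{CT}. The BRST description of cosets is that of
\cite{KS}, and a physical relation between Toda theory and complex gauge groups
appears in \cite{CJ}. Kac determinants were derived from cosets in \cite{KW},
and our computation of them uses an argument of Jantzen \cite{Jantzen}.

Section 2 fixes the notation and contains two lemmas. In section 3 we recall
the coset realization, equip it with a conjugation and twist it. Section 4
gives the construction and the main result, Proposition 6. A determinant
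calculation is carried out in appendix A, and appendix B works out the cases
$sl_2$ and $sl_3$.

\section{Definitions and conventions}

Let $\g$ be a simply laced simple Lie algebra with Cartan subalgebra $\h$, rank
$r$, Coxeter number $h^\vee$ and Weyl vector $\rho$. The invariant bilinear
form $(\ ,\ )$ gives the roots square length $2$ and identifies $\g$ with its
dual. We write $x\mapsto x^*$ for the adjoint with respect to the compact real
form. Throughout we fix $y>0$ and put
\begin{equation}
\kappa=k+h^\vee=-\tfrac12-\ri y,
\qquad
c=r+\frac{h^\vee\dim\g}{|\kappa|^2}.
\label{level}
\end{equation}
As $y$ varies, $c$ runs through (\ref{range}). Note that $\kappa\notin\R$ and
$k+\bar k+1=-2h^\vee$. We denote by $V^k$ the universal affine vertex algebra
of $\g$ at level $k$, and by $V_1$ the simple one at level one, which is the
algebra of free bosons on the root lattice. A field of weight $d$ is expanded
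as $\sum_s w_sz^{-s-d}$.

\subsection{Twisted currents}

Let $\sigma$ be a diagram automorphism of $\g$, possibly the identity. For the
non-trivial symmetry of $A_{2l}$ we modify it by an inner automorphism, so that
$\sigma$ has order four and $\g^\sigma=C_l$; we call this the exceptional case.
In all cases $\sigma$ preserves $\h$ and commutes with $*$. The space
$\ft=\h^\sigma$ is a Cartan subalgebra of the simple Lie algebra $\g^\sigma$
and contains regular elements of $\g$. Let $\mathsf W_\sigma$ be the Weyl group
of $\g^\sigma$, and $\ft_\R$ the real span of its roots.

We use the following facts from \cite{Kac,Li}. The twisted affine algebra
$\hat\g$ is spanned by a central element $K$ and the modes $x_s$ with
$\sigma x=e^{2\pi\ri s}x$. Its real roots are pairs $(\alpha,s)$ of a non-zero
$\ft$-weight and a mode number. Setting $t_\alpha=\frac12(\alpha,\alpha)$, they
are given by
\begin{equation}
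\alpha\ \hbox{a root of}\ \g^\sigma,\qquad s\in t_\alpha\Z .
\label{roots}
\end{equation}
In the exceptional case there are also the pairs for which $2\alpha$ is a long
root, $t_\alpha=\frac14$ and $s/t_\alpha$ is odd. Let $\Gamma$ be the lattice
spanned by all these $\alpha$.

The basic module $\F$ of $\hat\g$ is a unitary $\sigma$-twisted $V_1$-module.
Its $\ft$-weights form the lattice $\Gamma$. The space of weight $\gamma$ is a
Fock space of the twisted bosons $\h$, with lowest energy
$\Delta_\sigma+\frac12|\gamma|^2$ for a constant $\Delta_\sigma$. It contains
$p(n)$ states at height $n$ above this energy, where
\begin{equation}
\sum_n p(n)q^n=\prod_{s>0}(1-q^s)^{-\dim\h_{[s]}}
\end{equation}
and $\h_{[s]}$ is the $e^{2\pi\ri s}$-eigenspace of $\sigma$. We call the
lowest vector of weight zero $v_0$.

For $\mu\in\ft_\R$ put
\begin{equation}
\tau=\sigma\circ\exp(-2\pi\ri\,\ad_\mu),\qquad \fl=\g^\tau .
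\label{tau}
\end{equation}
Then $\fl$ is reductive with Cartan subalgebra $\ft$. The order of $\tau$ may
be infinite; the formalism of twisted modules applies with real mode numbers
\cite[section 2]{KMPR}. The $\tau$-twisted currents are obtained by the
relabelling
\begin{equation}
x^\tau_s=x_{s+(\alpha,\mu)}+\delta_{s,0}(\mu,x)K
\qquad(x\ \hbox{of weight}\ \alpha).
\label{flow}
\end{equation}
When we use these modes we speak of the $\tau$-picture. The sign of $s$ in
(\ref{flow}) gives a decomposition $\hat\g=\fu_-+\fl+\C K+\fu_+$.

The twisted Sugawara formula \cite[eq.~(4.29)]{FP} shows that at level $k$
\begin{equation}
2\kappa L_0=C_\fl+2\zeta^\tau_0+\hbox{const}
\label{sug}
\end{equation}
on $\fu_+$-invariants and on $\fu_-$-coinvariants. Here $C_\fl$ is the Casimir
operator, and the central element $\zeta\in\ft_\R$ of $\fl$ is defined by
\begin{equation}
(\zeta,x)=-\frac12\sum_{0<s<1}s\,
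\mathrm{tr}\bigl(\ad_x\big|\ker(\tau-e^{2\pi\ri s})\bigr),\qquad x\in\fl .
\label{zeta}
\end{equation}
Choose positive roots of $\fl$ and adjoin the roots of $\fu_+$. Comparison of
(\ref{sug}) with the Casimir operator of $\hat\g$ shows that the affine Weyl
vector has $\ft$-component $\rho_\fl+\zeta$ in the $\tau$-picture.

\stat{Lemma 1.} {\em In the $\tau$-picture, the lowest vector of $\F$ of
weight $\gamma\in\mu+\Gamma$ generates the irreducible $\fl$-module $E_\gamma$
of extremal weight $\gamma$.}

\prf In this picture the weights form $\mu+\Gamma$, and the lowest energy at
weight $\gamma$ is again $\Delta_\sigma+\frac12|\gamma|^2$. Choose the positive
roots $\alpha$ of $\fl$ so that $\gamma$ is dominant. Then
$|\gamma+\alpha|>|\gamma|$. Since $\fl$ preserves the finite dimensional energy
eigenspaces, our vector is a highest weight vector. \QED

For an $\fl$-module $X$, let $\hat X$ be the level $k$ module induced from $X$,
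where $\fu_+$ acts on $X$ by zero and $x_0^\tau$ acts as $x-(\zeta,x)$. It is
graded by depth, with $X$ in depth zero. The {\em leading term} of a vector in
$\hat X\otimes\F$ is its component in $X\otimes\F$.

\stat{Lemma 2.} {\em If $X$ has a real infinitesimal character, then the
canonical map from $\hat X$ to the corresponding graded coinduced module is
bijective. Taking the leading term gives a bijection
$(\hat X\otimes\F)^{\fu_+}\to X\otimes\F$.}

\prf In both the induced and the coinduced module, each depth is the tensor
product of $X$ with a finite dimensional module with real weights. By Kostant's
theorem \cite{Kostant}, its infinitesimal characters differ from that of $X$ by
such weights. Hence $C_\fl+2\zeta_0^\tau$ has real spectrum. On the other hand,
$2\kappa L_0$ increases by $2\kappa n\notin\R$ between depth $0$ and depth
$n>0$. By (\ref{sug}) there are neither $\fu_+$-invariants nor
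$\fu_-$-coinvariants in positive depth. The first fact makes the canonical map
injective, and the second makes it surjective. The last assertion is Frobenius
reciprocity for the coinduced module, as $\fu_+$ acts locally nilpotently on
$\F$. \QED

\subsection{Harish-Chandra modules}

We regard the simply connected complex group of $\fl$ as a real group. Its
Harish-Chandra modules are the finitely generated $(\fl\oplus\fl)$-modules
that, under the diagonal $\fl$, are direct sums of finite dimensional
irreducible modules with finite multiplicities. A sesquilinear pairing is
invariant if the adjoint of $(x,x')$ is $(x'^*,x^*)$. A module is unitary if it
has a positive definite invariant form.

Let $M(\lambda)$ be the Verma module of $\fl$ of highest weight
$\lambda-\rho_\fl$, and $M(\lambda)^\vee$ its dual in category $\mathcal O$.
The weight $\mu$ is integral for $\fl$ by Lemma 1. For $\nu\in\ft_\R$ the
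principal series module is
\begin{equation}
X(\mu,\nu)=\mathrm{Hom}_\C\bigl(M(\lambda'),M(\lambda)^\vee\bigr)_{\rm fin},
\qquad \lambda=\nu-\tfrac12\mu,\quad\lambda'=\nu+\tfrac12\mu .
\label{ps}
\end{equation}
The first copy of $\fl$ acts on the target, the second acts on the source, and
we take the vectors that are finite under the diagonal. The following facts are
classical \cite{Duflo}.

\begin{itemize}
\item For finite dimensional $E$, the space $(X(\mu,\nu)\otimes E)^\fl$ is
naturally the $\mu$-weight space of $E$. The module $X(\mu,\nu)$ has finite
length, and a unique composition factor $Y(\mu,\nu)$ contains $E_\mu^*$.
\item Two modules $Y$ are isomorphic exactly when their parameters are
conjugate under the Weyl group of $\fl$. In particular, $Y(\mu,\nu)$ does not
depend on the choice of positive roots.
\item There is a non-degenerate invariant pairing of $Y(\mu,\nu)$ with
$Y(\mu,-\nu)$.
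\end{itemize}

\noindent
In this normalization $Y(0,\rho_\fl)$ is the trivial representation.

\section{Coset homomorphism and its equivariance}

\subsection{Recall of the coset realization}

The starting point is a theorem of Arakawa, Creutzig and Linshaw, which holds
for every non-rational $k$.

\stat{Proposition 1 \cite[Main Theorems 2 and 3]{ACL}.} {\em The commutant $\W$
of the diagonal currents in $V^k\otimes V_1$ is the universal principal
$\W$-algebra of $\g$ at the level $\ell$ given by
$\ell+h^\vee=\kappa/(\kappa+1)$. Under the diagonal currents,
$V^k\otimes V_1$ is a direct sum of Weyl modules. If $v_\Lambda$ is the highest
vector of the level $k$ Weyl module of dominant integral weight $\Lambda$, then
the Zhu algebra $Z(\g)$ of $\W$ acts on $v_\Lambda\otimes1$ by the
infinitesimal character $(\Lambda+\rho)/(\kappa+1)$.}
\medskip

The central charge of $\W$ is the number $c$ in (\ref{level}). The algebra is
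freely generated by fields $W^1,\dots,W^r$, whose weights $d_i$ are the degrees
of the basic invariants of $\g$. An element of $\W$ of weight $d$ involves at
most $d$ currents of $V^k$. Its part with exactly $d$ currents is an invariant
polynomial on $\g$, which we call its symbol.

\stat{Lemma 3.} {\em The symbols $P_i$ of the $W^i$ form a system of basic
invariants.}

\prf The eigenvalue of $W^i_0$ on $v_\Lambda\otimes1$ is a polynomial in
$\Lambda+\rho$ of degree at most $d_i$, whose part of degree $d_i$ is
$P_i|_\h$. By Proposition 1 these polynomials generate the Weyl invariants.
Their Jacobian is therefore a non-zero multiple of the product of the positive
roots. This has degree $\sum_i(d_i-1)$, so it is also the Jacobian of the
$P_i|_\h$. \QED

Since $k$ is not real, $\W$ does not inherit a conjugation from
$V^k\otimes V_1$. We therefore consider
\begin{equation}
\mathcal V=V^k\otimes V^{\bar k}\otimes V_1 .
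\end{equation}
Let $\phi$ be the antilinear involution of $\mathcal V$ that exchanges the
first two factors and applies $x\mapsto-x^*$ to all currents. The total
currents $J(x)$ of $\mathcal V$ have level $-2h^\vee$. We can thus adjoin
fermionic ghosts $\mathsf b(x)$ and $\mathsf c$, of weights $1,0$ and ghost
numbers $-1,1$, and form the BRST differential $\mathsf d$. It satisfies
\begin{equation}
[\mathsf d,\mathsf b(x)]_+=J(x)+J^{\rm gh}(x),
\qquad
J^{\rm gh}(x)=\sum_j:\!\mathsf b([x,T_j])\,\mathsf c^j\!:\,,
\label{brst}
\end{equation}
where $T_j$ is a basis of $\g$ and $\mathsf c^j$ is conjugate to
$\mathsf b(T_j)$.

\stat{Proposition 2.} {\em There is an antilinear involution $\theta$ of $\W$,
fixing the conformal vector, such that $\phi w-\theta w$ is $\mathsf d$-exact
for every $w\in\W$.}

\prf Let $H$ be the BRST cohomology relative to $\g$. A Weyl module of level
$k+1$ is coinduced from its top $E$, while $V^{\bar k}$ is induced. The
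relative cohomology of their tensor product is therefore $E^\g$, in degree zero
\cite{FGZ}. By Proposition 1 the natural homomorphism $\W\to H$ is an
isomorphism. Now $\phi$ extends to the ghosts so as to commute with
$\mathsf d$. It thus acts on $H$, and this defines $\theta$. As $\theta$
preserves the grading and the weight two space is one dimensional, it fixes the
conformal vector. \QED

A sesquilinear pairing of twisted $\W$-modules is called {\em invariant} if
\begin{equation}
\langle w_su,u'\rangle=(-1)^d\langle u,(\theta w)_{-s}u'\rangle
\label{inv}
\end{equation}
for all quasi-primary $w$ of weight $d$. A module is {\em unitary} if it has a
positive definite invariant form. We shall see that $\W$ itself is unitary.
A unitary structure on a simple vertex operator algebra is unique up to
automorphisms \cite{CKLW}, so this is the usual notion of unitarity.

\subsection{Equivariance and highest weights}

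Every automorphism of $\g$ acts on $V^k\otimes V_1$ and preserves $\W$. The
inner ones act trivially on $\W$, since they are generated by diagonal zero
modes. For the inclusion $\iota:\W\to V^k\otimes V_1$ this means that
\begin{equation}
\tau\circ\iota=\iota\circ\sigma\qquad\hbox{for every }\mu .
\end{equation}
As in \cite[Proposition 3]{FP}, a tensor product of $\tau$-twisted modules of
$V^k$ and $V_1$ is therefore a $\sigma$-twisted $\W$-module. The relabelling
(\ref{flow}) does not change this module. Indeed, it is implemented by Li's
operator \cite{Li}, which is built from the non-negative modes of the diagonal
current of $\mu$ and so fixes $\W$ pointwise.

By Lemma 3, any homogeneous elements whose symbols form a system of basic
invariants can serve as generators. We take the $W^i$ to be eigenvectors of
$\sigma$. A {\em highest weight module} is a $\sigma$-twisted module generated
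by a vector that is killed by the $W^i_s$ with $s>0$ and is an eigenvector of
the zero modes of the $\sigma$-invariant $W^i$. These zero modes generate the
twisted Zhu algebra \cite{DSK}. An irreducible highest weight module is thus
determined by their eigenvalues.

\stat{Lemma 4.} {\em Let $\mu=0$, and let $X$ be a $\g^\sigma$-module with
infinitesimal character $a\in\ft$. The zero modes act on
$X\otimes v_0\subset\hat X\otimes\F$ by a system of scalars $\chi_a$. The map
$a\mapsto\chi_a$ is a bijection from $\ft/\mathsf W_\sigma$ onto the set of all
systems of eigenvalues.}

\prf For invariant $W^i$, the mode $W^i_0$ acts on $X\otimes v_0$ through an
element of $U(\g^\sigma)$ with symbol $P_i|_{\g^\sigma}$. This element is
central, because $v_0$ is $\g^\sigma$-invariant. The restrictions of the
$\sigma$-invariant $P_i$ freely generate $\C[\ft]^{\mathsf W_\sigma}$
\cite{Springer}. Hence our elements freely generate the centre of
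$U(\g^\sigma)$. \QED

We write $\bL_\sigma(a)$ for the irreducible module with highest weight
$\chi_a$. The twisted Sugawara formula and the very strange formula \cite{Kac}
give its lowest conformal weight as
\begin{equation}
\Delta(a)=\Delta_\sigma+\frac{(\rho,\rho)-(a,a)}{2|\kappa|^2}.
\label{weight}
\end{equation}

\section{Unitary modules from twisted constituents}

\subsection{A polynomial family of modules}

The hyperplanes $(\alpha,\xi)=s$ attached to the real roots cut $\ft_\R$ into
alcoves. For an alcove $C$, call $(\alpha,s)$ positive if $s>(\alpha,\xi)$ for
$\xi\in C$. This defines subalgebras $\hat\fn_\pm$ and a Weyl vector, whose
$\ft$-component in the original labelling is denoted by $\rho_C$. For
$a\in\ft$, let $\hat M$ be the level $k$ Verma module of highest weight
$a-\rho_C$, and $\hat M^\vee$ its dual. We set
\begin{equation}
\N_C(a)=\{u\in\hat M^\vee\otimes\F\ |\ \hat\fn_+u=0,\
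u\hbox{ has $\ft$-weight }a-\rho_C\}.
\end{equation}
This is a $\sigma$-twisted $\W$-module. Taking the coefficient of the highest
vector of $\hat M^\vee$ identifies it with the zero weight space $\F[0]$. The
line corresponding to $v_0$ is called its {\em top}. To a real root we attach
the numbers
\begin{equation}
A=\frac{(a,\alpha)+\kappa s}{t_\alpha},\qquad
A'=\frac{(a,\alpha)+(\kappa+1)s}{t_\alpha}.
\label{AA}
\end{equation}

\stat{Proposition 3.} {\em The modes of $\W$ act on $\N_C(a)\simeq\F[0]$ by
matrices that are polynomial in $a$. Moreover:

(i) If there is no positive real root for which $A$ and $A'$ are both positive
integers, then $\N_C(a)$ is generated by its top.

(ii) If there is no positive real root for which $A$ and $A'$ are both negative
integers, then every non-zero submodule contains the top.}
\medskip

The proof is given in appendix A and does not use the rest of this section.

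\subsection{Application to unitarity}

Every $a\in\ft$ can be written uniquely as
\begin{equation}
a=\nu+\ri y\mu,\qquad\mu,\nu\in\ft_\R .
\label{param}
\end{equation}
We use this $\mu$ in (\ref{tau}) and work in the $\tau$-picture. The reason for
the choice is that
\begin{equation}
a+\kappa\mu=\lambda,\qquad a+(\kappa+1)\mu=\lambda'
\label{real}
\end{equation}
are then the real weights appearing in (\ref{ps}).

Let $X$ be a Harish-Chandra module with real infinitesimal character. We induce
the first copy of $\fl$ to level $k$ and the second to level $\bar k$, each
with the shift by $-\zeta$ used in Lemma 2. This gives a module $\tilde X$, and
$\tilde X\otimes\F$ is a $\tau$-twisted $\mathcal V$-module. The subspace
generated from $X$ by the first copy alone is $\hat X$. Define
\begin{equation}
\Phi(X)=\{u\in\hat X\otimes\F\ |\ J(x)_su=0\ \ (s>0),\quad
J(x)_0u=-2(\zeta,x)u\}.
\label{Phi}
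\end{equation}
Since $\W$ commutes with the total currents, this is a $\sigma$-twisted
$\W$-module. The positive modes of the second copy kill $\hat X$. Lemma 2
therefore shows that the leading term gives an isomorphism of vector spaces
\begin{equation}
\Phi(X)\simeq(X\otimes\F)^\fl .
\label{lead}
\end{equation}
In particular $\Phi$ is exact. The grading of $\Phi(X)$ corresponds, up to a
shift, to the energy in $\F$.

\stat{Proposition 4.} {\em $\Phi(Y(\mu,\nu))$ is isomorphic to
$\bL_\sigma(a)$.}

\prf A choice of positive roots of $\fl$ is the same as an alcove $C$ whose
closure contains $\mu$. By (\ref{real}), the highest weight of $\hat M$ in the
$\tau$-picture is $\lambda-\rho_\fl-\zeta$. Thus Lemma 2 identifies
$\hat M^\vee$ with the module induced from $M(\lambda)^\vee$. Evaluation on the
highest vector of $M(\lambda')$ maps $X(\mu,\nu)$ to $M(\lambda)^\vee$, and it
induces a $\W$-homomorphism
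\begin{equation}
\Phi(X(\mu,\nu))\longrightarrow\N_C(a).
\label{ev}
\end{equation}
It is bijective, since it respects the identifications of both sides with the
space of weight $\mu$ in $\F$. (This is $\F[0]$ in the original labelling.) By
Lemma 1 the top comes from $E_\mu^*\subset X(\mu,\nu)$. Hence the subquotient
$\Phi(Y)$, where $Y=Y(\mu,\nu)$, contains the top.

In (\ref{AA}) we have
$t_\alpha A=(\lambda,\alpha)+\kappa(s-(\alpha,\mu))$. This is real only if
$s=(\alpha,\mu)$, that is, only for a root of $\fl$. In that case
$t_\alpha(A+A')=2(\nu,\alpha)$.

First choose the positive roots of $\fl$ so that $\nu$ is antidominant. Then
Proposition 3(i) applies. A subquotient containing the top must be a quotient,
so $\Phi(Y)$ is generated by its top. For the opposite choice, Proposition
3(ii) applies. A subquotient containing the top must now be a submodule, so
every non-zero submodule of $\Phi(Y)$ contains the top. As $Y$ is the same for
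both choices, $\Phi(Y)$ is irreducible.

It remains to find the eigenvalues $\chi_{a,C}$ of the zero modes on the top of
$\N_C(a)$. They are polynomial in $a$. If the closure of $C$ contains $0$, they
equal $\chi_a$ by Lemma 4. If $C$ and $C'$ share a wall, take $\mu$ on that
wall. For every real $\nu$, both $\chi_{a,C}$ and $\chi_{a,C'}$ are the highest
weight of $\Phi(Y(\mu,\nu))$. The set $\ft_\R+\ri y\mu$ is Zariski dense in
$\ft$, so the two polynomial maps coincide. Passing from alcove to alcove, we
get $\chi_{a,C}=\chi_a$ for all $C$. \QED

\stat{Proposition 5.} {\em Let $X$ and $X'$ be Harish-Chandra modules with real
infinitesimal characters and an invariant pairing. Under (\ref{lead}), the
product of this pairing with the scalar product of $\F$ is an invariant pairing
of $\Phi(X)$ and $\Phi(X')$.}

\prf The given pairing extends to $\tilde X\times\tilde X'$ in such a way that
the adjoint of $x_s$ in one copy is $(x^*)_{-s}$ in the other copy. Tensor it
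with the scalar product of $\F$. The currents generate $\mathcal V$, so
invariance extends from them to all fields (see \cite{DL}). That is,
\begin{equation}
\langle w_su,u'\rangle=(-1)^d\langle u,(\phi w)_{-s}u'\rangle
\label{adj}
\end{equation}
for quasi-primary $w\in\mathcal V$ of weight $d$.

Now let $u\in\Phi(X)$ and $u'\in\Phi(X')$. The adjoint of a negative mode of
the first copy is a positive mode of the second copy, which kills $\hat X$ and
$\hat X'$. Thus only the leading terms contribute to $\langle u,u'\rangle$, and
this is the pairing in the statement. By (\ref{adj}) and Proposition 2, it
suffices to show that the modes of a $\mathsf d$-exact element of $\mathcal V$
have zero matrix elements between $u$ and $u'$.

To this end we twist the ghosts by $\tau$ as well. Their Fock space has a
vacuum $\Omega$ killed by $\mathsf b_s$ for $s\ge0$ and by $\mathsf c_s$ for
$s>0$. The BRST current is $\tau$-invariant, so $\mathsf d$ acts in the twisted
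module, and $(\mathsf d\eta)_s=[\mathsf d,\eta_s]_+$ for odd $\eta$. The
correction term in the twisted normal ordered product \cite[eq.~(4.9)]{FP}
gives, with (\ref{zeta}),
\begin{equation}
J^{\rm gh}(x)_0\,\Omega=2(\zeta,x)\,\Omega,\qquad x\in\fl .
\end{equation}
By (\ref{Phi}), all non-negative modes of $J+J^{\rm gh}$ therefore kill
$u'\otimes\Omega$. By (\ref{brst}), the vector $\mathsf d(u'\otimes\Omega)$ is
killed by all $\mathsf b_s$ with $s\ge0$, so it contains no
$\mathsf c$-oscillator. As it has ghost number $1$, it vanishes.

Next let $f$ be the functional $\langle u,\cdot\rangle$ tensored with the
coefficient of $\Omega$. For $s<0$ it vanishes on the images of $\mathsf b_s$
and of $J_s+J^{\rm gh}_s$. By (\ref{brst}), $f\circ\mathsf d$ vanishes on the
images of these $\mathsf b_s$. Their span contains all vectors of ghost number
$-1$, and hence $f\circ\mathsf d=0$. We conclude that
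$f([\mathsf d,\eta_s]_+(u'\otimes\Omega))=0$, as required. \QED

For $\sigma=1$, $\mu=0$ and the trivial module we have $\Phi(\C)=\W$, so $\W$
is unitary, as announced in subsection 3.1. The general case is our main
result.

\stat{Proposition 6.} {\em Let $\g$ be simply laced, let $c$ lie in the range
(\ref{range}), and let $\bL_\sigma(a)$ be any irreducible $\sigma$-twisted
highest weight module of $\W$. Write $a=\nu+\ri y\mu$ with real $\mu,\nu$, and
let $Y(\mu,\nu)$ be the irreducible Harish-Chandra module of the complex group
with Lie algebra $\fl$ given by (\ref{tau}).

(i) $\bL_\sigma(a)$ has a non-zero invariant Hermitian form if and only if
$Y(\mu,\nu)$ has one. This happens exactly when some $w\in\mathsf W_\sigma$
satisfies $w\mu=\mu$ and $w\nu=-\nu$. With suitable normalization there is then
an isometry
\begin{equation}
\bL_\sigma(a)\simeq\bigl(Y(\mu,\nu)\otimes\F\bigr)^\fl .
\label{main}
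\end{equation}

(ii) $\bL_\sigma(a)$ is unitary if and only if $Y(\mu,\nu)$ is unitary.}

\prf Apply Propositions 4 and 5 to the pairing of $Y(\mu,\nu)$ with
$Y(\mu,-\nu)$. They show that the Hermitian dual of $\bL_\sigma(a)$ is
$\bL_\sigma(-\bar a)$. By Lemma 4, a non-zero invariant form exists exactly
when $-\bar a=wa$ for some $w\in\mathsf W_\sigma$. This is the condition in
(i).

The stabilizer of $\mu$ in $\mathsf W_\sigma$ is generated by reflections in
roots of $\g^\sigma$ orthogonal to $\mu$, and these are roots of $\fl$.
Conversely, the Weyl group of $\fl$ is contained in $\mathsf W_\sigma$. The
condition is therefore equivalent to $Y(\mu,\nu)\simeq Y(\mu,-\nu)$. An
invariant form on an irreducible module is unique up to scale, so Proposition 5
gives (\ref{main}).

For (ii), decompose the right hand side of (\ref{main}) orthogonally as
\begin{equation}
\bigoplus_\gamma\mathrm{Hom}_\fl\bigl(E_\gamma^*,Y(\mu,\nu)\bigr)\otimes
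\mathrm{Hom}_\fl(E_\gamma,\F),
\label{dec}
\end{equation}
with $\gamma$ dominant. If the first factor is non-zero, then $\mu$ is a weight
of $E_\gamma$, so that $\gamma\in\mu+\Gamma$. The second factor is then
non-zero by Lemma 1, and it is positive definite. Hence the sum is positive
definite if and only if all the first factors are, which is the unitarity of
$Y(\mu,\nu)$. \QED

The decomposition (\ref{dec}) also determines the signature when the form is
indefinite. Let $\varepsilon_\gamma$ be the signature of its first factor. The
multiplicity of $E_\gamma$ in $\F$ is the alternating sum of the multiplicities
of the weights $\gamma+\rho_\fl-w\rho_\fl$. By the Weyl denominator formula,
the generating function of the signatures of the $L_0$-eigenspaces of
$\bL_\sigma(a)$ is thus
\begin{equation}
\frac{q^{\Delta(a)}}{\prod_{s>0}(1-q^s)^{\dim\h_{[s]}}}
\sum_\gamma\varepsilon_\gamma\,q^{\frac12(|\gamma|^2-|\mu|^2)}
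\prod_{\alpha>0}\bigl(1-q^{(\gamma+\rho_\fl,\alpha)}\bigr),
\label{sig}
\end{equation}
where $\alpha$ runs over the positive roots of $\fl$.

\subsection{How to list the unitary modules?}

The set of unitary pairs $(\mu,\nu)$ does not depend on $c$ within
(\ref{range}). To find it, one first reads off $\fl$. Its roots are those
$\alpha$ for which the pair $(\alpha,s)$ with $s=(\alpha,\mu)$ is a real root.
For $\sigma=1$ they are simply the roots with $(\alpha,\mu)\in\Z$. One then
requires $\nu$ to vanish on the centre of $\fl$ and consults the unitary duals
of the simple factors.

If $\g$ is of type $A$ or $D$ and $\sigma$ is not a triality, these factors are
classical. Their unitary duals are given in \cite{Vogan,Barbasch}; see
\cite{WZ} for genuine representations of spin groups. In the triality sectors
$\fl$ has rank two, and the answer is contained in \cite{Duflo2}. For the
factors of type $E$ or $F$, which occur only when $\g$ is of type $E$, the
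unitarity of a given $Y(\mu,\nu)$ is decided by the finite algorithm of
\cite{ALTV}.

No simpler answer is possible. If $\sigma=1$ and $\mu$ is an integral weight,
then $\fl=\g$. These $Y(\mu,\nu)$ exhaust the irreducible Harish-Chandra
modules with real infinitesimal character \cite{Duflo}, and inequivalent ones
give inequivalent $\W$-modules. A list of the unitary $\W$-modules at a single
value of $c$ therefore contains this whole part of the unitary dual of the
complex group.

For an explicit family, let $H\in\h$ be the semisimple element of any
$sl_2$-triple in $\g$. The spherical special unipotent representation
$Y(0,H/2)$ is unitary \cite{Barbasch,DMB}. Every nilpotent orbit of $\g$ thus
gives a unitary module $\bL_1(H/2)$ throughout (\ref{range}). The principal
orbit gives the vacuum module.

\section{Concluding remarks}

We have shown that, in the range (\ref{range}), the invariant form on an
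irreducible highest weight module of a simply laced principal $\W$-algebra is
the product form on $(Y\otimes\F)^\fl$. Twisting by inner automorphisms is
needed even for untwisted $\W$-modules, since untwisted constituents with real
infinitesimal character reach only the weights (\ref{param}) with integral
$\mu$.

The result has two limitations. First, we make no statement outside
(\ref{range}). There $\kappa$ is real or infinite, and the proofs of Lemma 2
and Proposition 5 do not apply. Second, when $\fl$ has a factor of type $E$ or
$F$, Proposition 6 provides an exact and decidable criterion, but we do not
turn it into a closed list.

\appendix

\section{Proof of Proposition 3}

Fix the alcove $C$ and write $\N=\N_C(a)$. We compare $\N$ with the $\W$-module
$\M$ formed by the $\hat\fn_-$-coinvariants of $\hat M\otimes\F$ of
$\ft$-weight $a-\rho_C$. If $v$ is the highest vector of $\hat M$, then
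$u\mapsto v\otimes u$ identifies $\F[0]$ with $\M$.

\medskip\noindent
{\em Step 1: polynomiality and leading terms.}
Write a mode of $\W$ as a sum of operators on $\F$ multiplied by monomials in
the modes of $V^k$, ordered as $\hat\fn_-$, $\ft$, $\hat\fn_+$. On $\N$, a
factor from $\hat\fn_-$ contributes zero. A factor from $\ft$ contributes the
highest weight, and a factor from $\hat\fn_+$ can be moved to $\F$ with a minus
sign. On $\M$ the roles of $\hat\fn_\pm$ are exchanged. Both actions are thus
polynomial in $a$.

For $s\neq0$, the mode $W^i_s$ acts on $\N$ with degree at most $d_i-1$ in $a$.
Only two parts of $W^i$ can reach this degree. One is the symbol $P_i$, with
exactly one factor outside $\ft$. The other consists of $d_i-1$ currents of
$V^k$ times one current of $V_1$; it is described by an equivariant homogeneous
polynomial map $R_i:\g\to\g$. The remaining parts either have at most $d_i-2$
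currents of $V^k$, or lie in $V^k$ and have $d_i-1$ currents, one of which must
carry a non-zero mode number. Hence, for $s>0$,
\begin{equation}
W^i_{\pm s}=\bigl(R_i^\pm(a)\bigr)_{\pm s}+\hbox{lower degree},
\qquad R_i^-=R_i,\quad R_i^+=R_i-dP_i .
\label{top}
\end{equation}
Here $R_i^\pm(a)\in\h$ acts through the bosons of $\F$. The maps $R_i^\pm$
depend only on the generators, and not on the sector in which they act.

\medskip\noindent
{\em Step 2: a bound on two determinants.}
Let $B_n^-$ be the matrix whose columns are the ordered monomials of energy $n$
in the negative modes of the $W^i$, applied to the top of $\N$. Let $B_n^+$ be
the matrix whose rows are the ordered monomials in the positive modes, viewed
as maps from height $n$ to the top. At a regular $a\in\ft$, the $dP_i(a)$ form
a basis of $\h$ with the same $\sigma$-eigenvalues as the $W^i$. Both matrices
are therefore square, of size $p(n)$.

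Let $e(s)=e(-s)$ be the sum of $d_i-1$ over the generators with eigenvalue
$e^{2\pi\ri s}$. A given mode of energy $s$ occurs $\sum_{m\ge1}p(n-ms)$ times
altogether in the monomials of energy $n$. By Step 1,
\begin{equation}
\deg\det B_n^\pm\le D_n:=\sum_{s>0}\sum_{m\ge1}e(s)\,p(n-ms).
\label{bound}
\end{equation}

\medskip\noindent
{\em Step 3: their factors.}
For generic $a$ we have $\hat M=\hat M^\vee$, and $\hat M\otimes\F$ is a direct
sum of irreducible Verma modules. The natural map $S$ from singular vectors to
coinvariants is then invertible. It restricts to a $\W$-homomorphism
$\N\to\M$, which is rational in $a$. We compute its determinant as in
\cite{Jantzen}.

Use full affine weights $\eta$ of $\F$, with multiplicities $m_\eta$, and let
$S_\eta$ be the block of $S$ of weight $\eta$. Let $\Lambda$ be the highest
weight of $\hat M$ and $\mathsf P$ the Kostant partition function. Write
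$G_\Lambda(\beta)$ for the Shapovalov determinant at depth $\beta$. Under the
diagonal action, $\hat M\otimes\F$ is free over $U(\hat\fn_-)$ on
$v\otimes\F$. The singular vectors congruent to $v\otimes\F$ have Gram matrix
$S^{-1}$ relative to the contravariant form of $\F$. Replacing $v\otimes\F$ by
these vectors is a unitriangular change of basis. Computing the Gram
determinant at weight $\Lambda+\beta$ in both ways gives, up to a constant,
\begin{equation}
\prod_\eta G_\Lambda(\eta-\beta)^{m_\eta}
=\prod_\eta G_{\Lambda+\eta}(\eta-\beta)^{m_\eta}
(\det S_\eta)^{-\mathsf P(\eta-\beta)} .
\end{equation}
These relations determine the $\det S_\eta$ recursively. By the Kac--Kazhdan
formula \cite{KK}, $G_\Lambda(\beta)$ is the product of the factors
$((\Lambda+\hat\rho,\hat\alpha^\vee)-m)^{\mathsf P(\beta-m\hat\alpha)}$ over
positive real roots $\hat\alpha$ and $m\ge1$. The imaginary roots contribute
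only non-zero constants, since $\kappa\ne0,-1$. It follows that
\begin{equation}
\det S_\eta=\hbox{const}\cdot\prod_{\hat\alpha>0}\prod_{m\ge1}
\left(\frac{(\Lambda+\eta+\hat\rho,\hat\alpha^\vee)+m}
{(\Lambda+\hat\rho,\hat\alpha^\vee)-m}\right)^{m_{\eta+m\hat\alpha}}.
\end{equation}

Let $S_n$ be the block at height $n$ in $\F[0]$. For $\hat\alpha=(\alpha,s)$
put $j=s/t_\alpha=A'-A$. The factor above becomes $(A+j+m)/(A-m)$, with
exponent $p(n-t_\alpha m(m+j))$. If $j<0$, the factors with $0<m<-j$ cancel
under $m\mapsto-j-m$. The factors with $m=-j$ multiply to a constant times
$S_0^{p(n)}$. Thus $\det(S_n/S_0)$ is a constant multiple of $F_n^+/F_n^-$,
where
\begin{equation}
F_n^-=\prod(A-m)^{p(n-t_\alpha mm')},\qquad
F_n^+=\prod(A+m')^{p(n-t_\alpha mm')} .
\label{F}
\end{equation}
Both products run over the positive real roots and over $m,m'\ge1$ with
$m'-m=j$.

The polynomials $F_n^\pm$ are coprime. Indeed, if two of their linear factors
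are proportional, the ratio is real. Comparing the imaginary parts of the
constant terms shows that the two positive real roots are proportional, hence
equal. But $A-m\neq A+m'$.

The homomorphism $S/S_0$ preserves the top. Therefore $(S_n/S_0)B_n^-$ and
$B_n^+(S_n/S_0)^{-1}$ are the analogous matrices for $\M$, and these are
polynomial. We conclude that $F_n^\pm$ divides $\det B_n^\pm$.

\medskip\noindent
{\em Step 4: counting degrees.}
Changing the sign of a real root exchanges $m$ and $m'$. To count the factors
in (\ref{F}) we may therefore sum over all real roots with $\alpha>0$. By
(\ref{roots}), each positive root of $\g^\sigma$ contributes
$\sum_{m,m'\ge1}p(n-t_\alpha mm')$. In the exceptional case, each of the $l$
additional positive weights contributes
\begin{equation}
\sum_{m+m'\ {\rm odd}}p\bigl(n-\tfrac14mm'\bigr)
=2\sum_{s=\frac12,\frac32,\dots}\ \sum_{m\ge1}p(n-ms).
\end{equation}
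For integral $s$, the number $e(s)$ is the sum of the exponents of $\g^\sigma$,
which is its number of positive roots. For the non-integral $s$ that occur, we
have
\[
\begin{array}{c|ccccc}
\g & A_{2l-1} & A_{2l} & D_{l+1} & E_6 & D_4\ \hbox{(triality)}\\ \hline
d_i & 3,5,\dots,2l-1 & 3,5,\dots,2l+1 & l+1 & 5,9 & 4\\
e(s) & l(l-1) & l(l-1)+2l & l & 12 & 3
\end{array}
\]
In each case $e(s)$ is the number of positive roots of $\g^\sigma$ with
$s\in t_\alpha\Z$, plus $2l$ in the exceptional case. Hence
$\deg F_n^\pm=D_n$. By (\ref{bound}), $\det B_n^\pm$ is a constant multiple of
$F_n^\pm$.

\medskip\noindent
{\em Step 5: the constants are non-zero.}
First let the same generators act in the untwisted sector. There the generic
Verma module of $\W$ is irreducible \cite{Arakawa}, so $\det B_1^\pm$ is not
identically zero. By Step 4 its highest homogeneous part is a non-zero multiple
of $\prod_{\alpha>0}(a,\alpha)$. By (\ref{top}) this part is the determinant of
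the vectors $R_i^\pm(a)$. These vectors thus form a basis of $\h$ at every
regular $a\in\h$.

Now return to the sector $\sigma$ and take $a\in\ft$ regular in $\g$. The
monomials in the oscillators $(R_i^-(a))_{-s}$ give a basis of the Fock space
$\F[0]$. Those in the $(R_i^+(a))_s$ give a basis of its graded dual. By
(\ref{top}), the part of degree $D_n$ of $\det B_n^\pm$ is non-zero.

Consequently $\det B_n^\pm$ is a non-zero multiple of $F_n^\pm$. A factor of
$F_n^-$ vanishes only if $(A,A')=(m,m')$, and a factor of $F_n^+$ only if
$(A,A')=(-m',-m)$. Under the hypothesis of (i) all $B_n^-$ are invertible, and
under that of (ii) all $B_n^+$ are invertible. This proves Proposition 3. \QED

\section{The simplest examples: $sl_2$ and $sl_3$}

For $\g=sl_2$ we obtain the Virasoro algebra with $1<c<25$. An invariant form
exists if $\nu=0$ or $\mu=0$. The first case gives unitary principal series or
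unitary characters, and covers $\Delta\ge(c-1)/24$. In the second case put
$t=|(\nu,\alpha)|$, so that $\Delta=(c-1)(1-t^2)/24$. The spherical
representation of $SL_2(\C)$ is unitary exactly for $t\le1$. This is the
familiar condition $\Delta\ge0$. For $1<t<2$ the form is negative on all
non-trivial $SU(2)$-types, and (\ref{sig}) becomes
$q^\Delta(1-2q)/\prod_{n\ge1}(1-q^n)$.

For $\g=sl_3$ we have $c=2+24/|\kappa|^2$. In the untwisted sector an invariant
form exists if $\nu=0$, or if $\nu=t\alpha/2$ and $(\mu,\alpha)=0$ for a root
$\alpha$ and some $t>0$. By \cite{Vogan}, the unitary cases are $\nu=0$, the
complementary series with its endpoint, $0<t\le1$, and the trivial
representation $t=2$, $\mu=0$. By (\ref{weight}), every unitary module other
than the vacuum has $\Delta\ge(c-2)/32$. This agrees with \cite{CTW}.

In the twisted sector of $\W_3$ the field of weight three has half-integral
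modes. Here $\ft$ is one dimensional, $\Delta_\sigma=1/16$, and a module is
determined by $\Delta$. The modules with $\nu=0$ are unitary. For $\mu=0$ we
have $\fl=sl_2$, with a root of square length $2$, so unitarity means
$(\nu,\nu)\le\frac12$. Inserting this into (\ref{weight}), we find that for
$2<c<98$ the twisted module of lowest weight $\Delta$ is unitary if and only if
\begin{equation}
\Delta\ge\frac1{16}+\frac{c-2}{32}=\frac{c}{32}.
\end{equation}

\end{document}
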